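# Positivity of the Gross–Schoen height on a Zariski open subset of $\mathcal M_g$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhang, following Gillet–Soulé, conjectured that the height of the Gross–Schoen cycle is nonnegative and vanishes only when the cycle does. For all large $g$ we prove this over number fields, and for non-isotrivial curves over function fields of any characteristic, at every point of a dense open subset of $\mathcal M_g$. On this subset the height is at least an absolute constant times $\bar\omega^2$. Consequently, curves of large genus with torsion Ceresa cycle are not Zariski dense in $\mathcal M_g(\mathbb C)$, and each carries a nontrivial correspondence of absolutely bounded degree.

## 1. Introduction

Let $k$ be a number field or the function field of a curve. Let $X/k$ be a smooth, projective, geometrically connected curve of genus $g\ge2$, and put $\xi=K_X/(2g-2)$. Zhang [Z, Theorem 1.3.1] proved that for every divisor $e$ of degree one,
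$$\langle\Delta_e,\Delta_e\rangle\ \ge\ \langle\Delta_\xi,\Delta_\xi\rangle=\frac{2g+1}{2g-2}\,\bar\omega^2-\varphi. \tag{1}$$
Here $\bar\omega$ is the admissible dualising sheaf and $\varphi=\sum_v\varphi_v\log N(v)$. His Conjecture 1.4.1, a case of the arithmetic Hodge standard conjecture, says that this height is nonnegative and vanishes only if $\Delta_\xi=0$ in $\mathrm{CH}^2(X^3)_{\mathbb Q}$.

### Previous results

The best results known to me are the following.

* Nonnegativity holds over function fields of characteristic zero, and over any function field when there is no bad reduction [Z]. It is also known for special curves: hyperelliptic curves, and examples of low genus due to Yamaki, de Jong, Qiu–Zhang and Laga–Shnidman.
* Cinkir [C] proved Zhang's conjectured lower bounds for $\varphi_v$.
* Nonnegativity means $\bar\omega^2\ge\frac{2g-2}{2g+1}\varphi$. Improving on de Jong, Wilms [W] proved half of this bound, $\bar\omega^2\ge\frac{g-1}{2g+1}\varphi$. Looper–Silverman–Wilms proved the function field analogue.
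* Gao–Zhang [GZ] proved that for $g\geq3$ the normalised height is at least $\epsilon h_{\rm Fal}-C$ on a dense open subset of $\mathcal M_{g,\mathbb Q}$. Hain and Kerr–Tayou have related geometric results. The Gao–Zhang bound allows finitely many exceptions in each degree, so it gives neither the sign nor nonvanishing at all algebraic points of an open set.

### New results

Let $F_i=p_i^*(\mathrm{pt})$ and $\Delta$ be the fibre classes and the diagonal of $Y=X\times X$.

**Theorem 1.** There is an absolute constant $c>0$ with the following property. Suppose there are real numbers $A,B$ such that
$$AF_1+BF_2-\Delta\ \text{ is nef}\qquad\text{and}\qquad AB(A+B)<c\,g^2. \tag{$\star$}$$
Then
$$\langle\Delta_\xi,\Delta_\xi\rangle\ge c\,\bar\omega^2 .$$
Over a number field the height is at least $\frac c2(g-1)[k:\mathbb Q]$. Over a function field it is positive if $X$ is not isotrivial.

Condition $(\star)$ concerns only the geometric curve $X_{\bar k}$. Nothing is assumed about its reductions or its field of definition.

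**Theorem 2.** There is an absolute constant $N$ such that:

**(a)** For $g>N$, condition $(\star)$ defines an open substack of $\mathcal M_{g,\mathbb Z}$ that is dense in every characteristic and contains all smooth plane curves of genus $g$.

**(b)** In characteristic zero, $(\star)$ holds unless $Y_{\bar k}$ contains an irreducible curve $C$ with $C\cdot(F_1+F_2)\le N$ and $C\cdot\Delta\ge g/N$.

**(c)** In characteristic zero, $(\star)$ holds for all smooth complete intersection curves of genus $>N$, and for all curves of gonality $>N^2$ with $\operatorname{End}(\operatorname{Jac}X_{\bar k})=\mathbb Z$.

**Corollary 3.** For every complex curve satisfying $(\star)$, the cycle $\Delta_\xi$ and the Ceresa cycle $X-[-1]^*X$ (with base point $\xi$) are nonzero in the rational Chow groups. In particular, for $g>N$ the curves with torsion Ceresa cycle are not Zariski dense in $\mathcal M_g(\mathbb C)$.

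Some hypothesis is necessary in Theorem 1, since hyperelliptic curves have height zero. I do not prove Zhang's conjecture for curves failing $(\star)$, and these include all curves of small genus.

Theorem 1 comes from the following inequality.

**Theorem 4.** There are absolute constants $\gamma>0$ and $g_0$ such that, if $g\ge g_0$, $A,B\le g$, and $AF_1+BF_2-\Delta$ is nef, then
$$\Big(1+\frac{3AB(A+B)}{(2g-2)^2}\Big)\,\bar\omega^2\ \ge\ (1+\gamma)\,\varphi .$$
Over function fields one may take $\gamma=1/30$ and $g_0=2$.

The proof applies a Siegel lemma to $AF_1+BF_2-\Delta$. The use of such divisors, and of the vanishing of $H^2$, comes from Vojta's proof of the Mordell conjecture [V]. With admissible metrics the method gives only $\gamma=0$, which is not enough. The main work is to change the metric at each place so as to gain a fixed multiple of $\varphi_v$, uniformly in the curve and its genus.

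## 2. Conventions

We use adelic $\mathbb Q$-line bundles, written additively [Z95]. A metric is *semipositive* at a finite place if it is a uniform limit of relatively nef model metrics. It is semipositive at an infinite place if it is continuous with semipositive curvature current. *Integrable* means a difference of semipositive bundles. A function $u$ on $Y_v^{\rm an}$ also denotes the trivial bundle with $-\log\|1\|_v=u$.

We may extend $k$. So assume that $\xi$ is defined over $k$, that $k$ has no real places, and that the minimal regular model $\mathcal X$ is split semistable with smooth fibre components. In the function field case, assume the constant field is algebraically closed.

Put $n=2g-2$, $\bar\xi=\bar\omega/n$ and $\bar\xi_i=p_i^*\bar\xi$. Let $\bar\Delta$ be the diagonal with its admissible metric. Put
$$T=\Delta-F_1-F_2,\qquad \bar T=\bar\Delta-\bar\xi_1-\bar\xi_2 ,$$
so that $T\cdot F_i=0$ and $T^2=-2g$. We use two facts from [Z93] and [Z, §§2.2, 2.5, 3.5].

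**(F1)** The bundle $\bar\xi$ is nef, $\bar\Delta$ is integrable, and
$$\bar\xi_i^3=0,\qquad \bar\xi_1^2\bar\xi_2=\bar\xi_1\bar\xi_2^2=\bar\Delta\bar\xi_i\bar\xi_j=\frac{\bar\omega^2}{n^2},\qquad \bar\Delta^2\bar\xi_i=-\frac{\bar\omega^2}{n},\qquad \bar\Delta^3=\bar\omega^2-\varphi .$$

**(F2)** The bundle $a\bar\xi_1+b\bar\xi_2-\bar T$ is semipositive if $a,b>0$ and $ab>g^2$. Indeed, up to constants, $g\,l^2\bar\xi_1+g\,m^2\bar\xi_2-lm\bar T$ is the pullback of the canonically metrised symmetric theta bundle by $(x,y)\mapsto l(x-\xi)+m(y-\xi)$.

In proving Theorem 4 we may increase $A,B$ slightly and pass to the limit. We therefore fix
$$\bar S=A\bar\xi_1+B\bar\xi_2-\bar\Delta=a\bar\xi_1+b\bar\xi_2-\bar T,\qquad a=A-1,\quad b=B-1,$$
with $S$ ample and with rational $0<a\le b\le g$. Since $S^2=2ab-2g>0$, we have $b>1$.

## 3. A Siegel lemma

**Proposition 5.** Let $\bar L$ be an integrable bundle on $Y$, with $L$ ample, that is semipositive at the infinite places. Suppose that $\bar L+p_1^*\bar M$ is semipositive at all finite places for some integrable $\bar M$ on $X$. Then
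$$\bar L^3\le 3\,(L^2)\,(\bar L\cdot\bar\xi_1\cdot\bar\xi_2).$$

*Proof.* Adding a constant to $\bar L$ changes both sides equally. If the inequality fails, we may therefore assume
$$\bar L\bar\xi_1\bar\xi_2<0<\bar L^3. \tag{2}$$

Approximate $\bar L+p_1^*\bar M$ by relatively nef models, $\bar M$ by differences of relatively nef models, and the archimedean metrics of $\bar L$ by smooth positive metrics. Intersection numbers converge, so (2) persists. Thus we may assume that $\bar L$ comes from a bundle $\mathcal L$ on a normal projective model $\mathcal Y$, and that $\mathcal L$ is nef on the fibres of a morphism $p:\mathcal Y\to\mathcal X'$ extending $p_1$.

After a vertical blow-up, $\mathcal Y$ also carries a model $\mathcal A$ of $L$ that is ample over the base. Replacing $\mathcal L$ by $(1-\epsilon)\mathcal L+\epsilon\mathcal A$ makes it $p$-ample. Subtracting fibres from $\mathcal A$ and scaling, we may write $\mathcal L=\mathcal A+E$, where $E$ is an effective vertical Cartier divisor. Give $\mathcal A$ the archimedean metrics of $\mathcal L$.

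Let $\pi$ be the structure map of $\mathcal Y$ and let $m\gg0$. The higher direct images of $m\mathcal A$ under $\pi$ vanish, as do those of $m\mathcal L$ under $p$. Since $\mathcal X'$ has relative dimension one, $R^2\pi_*(m\mathcal L)=0$. Hence
$$H^2(mE,m\mathcal L)=0,\qquad \pi_*(m\mathcal L)/\pi_*(m\mathcal A)=H^0(mE,m\mathcal L).$$
The length of this quotient, weighted by $\log N(v)$, is therefore at least
$$\chi(mE,m\mathcal L)=\sum_{j=1}^m\chi(E,m\mathcal A+jE)=\frac{m^3}{6}\big(\bar{\mathcal L}^3-\bar{\mathcal A}^3\big)+O(m^2).$$

By the arithmetic Hilbert–Samuel theorem of Gillet–Soulé and Zhang, the lattice $\pi_*(m\mathcal A)$ with its sup norm has Euler characteristic $m^3\bar{\mathcal A}^3/6+o(m^3)$. So that of $\pi_*(m\mathcal L)$ is at least $m^3\bar{\mathcal L}^3/6+o(m^3)$, while its rank is $O(m^2)$. Minkowski's theorem gives a nonzero section of $m\bar L$ of norm at most one at every place. Over function fields, Riemann–Roch gives the same conclusion.

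Since the $\bar\xi_i$ are nef, this implies $\bar L\bar\xi_1\bar\xi_2\ge0$, contradicting (2). ∎

## 4. The gain at finite places

Fix a finite place $v$. Let $G=G_v$, $\mu$, $K$ and $\delta$ be the admissible Green function, admissible measure, canonical divisor and total length of the reduction graph. Put
$$\tau=\int G(x,x)\,\mu,\qquad E=\int G(x,x)\,(n\mu-\delta_K).$$
As $G(x,x)\ge0$ and $K$ is effective, $E\le n\tau$. Also $E\ge0$, because $E$ is the Dirichlet energy of $x\mapsto G(x,x)$. The definition of $\varphi_v$ reads
$$\varphi_v=(2g+1)\tau+E/4-\delta/4.$$
Cinkir's theorem [C] gives $\delta\le39\varphi_v$ for all $g\ge2$. Hence
$$(2g+1)\tau\le\tfrac{43}{4}\varphi_v. \tag{3}$$

Let $\widetilde\Delta$ be the closure of the diagonal in the blow-up of $\mathcal X\times\mathcal X$ at its singular points. At $v$ we have $\bar\Delta=\widetilde\Delta+G$. Lemmas 3.5.2–3.5.4 of [Z] and their proofs give the local intersection numbers
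$$G\bar\xi_i\bar\xi_j=G\bar\Delta\bar\xi_i=0,\quad G\bar\Delta^2=-\varphi_v,\quad G\widetilde\Delta\bar\xi_i=\tau,\quad G\widetilde\Delta\bar\Delta=-n\tau,\quad G^2\widetilde\Delta=-E. \tag{4}$$

**Proposition 6.** Put $u_v=G_v/50$. Then, as local intersection numbers,
$$(\bar S-u_v)^3-\bar S^3\ge\varphi_v/30,\qquad u_v\bar\xi_1\bar\xi_2=0 .$$
Moreover, $\bar S-\sum_{v\nmid\infty}u_v+p_1^*\bar M$ is semipositive at all finite places for some integrable $\bar M$.

*Proof.* Substituting $G=\bar\Delta-\widetilde\Delta$ and using (3) and (4), we obtain
$$\begin{aligned}G\bar S^2&=-\varphi_v,\\ G^2\bar S&=\varphi_v-(A+B+n)\tau\ge-21\varphi_v,\\ G^3&=n\tau+E-\varphi_v\le21\varphi_v .\end{aligned}$$
With $\kappa=1/50$, the gain is at least $(3\kappa-63\kappa^2-21\kappa^3)\varphi_v\ge\varphi_v/30$.

The divisor $\widetilde\Delta+p_1^*\omega_{\mathcal X}$ is relatively nef. Indeed, it is trivial on $\widetilde\Delta$ by [Z, Lemma 3.1.2], and both summands have nonnegative degree on vertical curves not contained in $\widetilde\Delta$. At every finite place,
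$$\bar S-\kappa G=(a-\kappa)\bar\xi_1+(b-\kappa)\bar\xi_2-(1+\kappa)\bar T+\kappa\widetilde\Delta .$$
Since $b>\kappa$, (F2) shows that $\bar M=m\bar\xi+\kappa\omega_{\mathcal X}$ works for large $m$. ∎

## 5. A spectral estimate on Riemann surfaces

In §§5–6, $X$ is a compact Riemann surface and $\varphi$ is its local invariant. The letter $C$ denotes absolute constants. We use
$$dd^c=\frac i\pi\partial\bar\partial,\qquad \mathcal D(f)=\int df\wedge d^cf=\frac1{2\pi}\int|\nabla f|^2dA.$$

Choose holomorphic forms with $i\int\eta_j\wedge\bar\eta_l=\delta_{jl}$, and put $g\mu=i\sum\eta_j\wedge\bar\eta_j$. At each point, $g\mu$ is the maximum of $i\eta\wedge\bar\eta$ over holomorphic forms $\eta$ of norm one. The Green function satisfies $dd^c_yG(x,y)=\mu-\delta_x$ and $\int G(x,\cdot)\mu=0$. For measures $\sigma,\sigma'$ write $G(\sigma,\sigma')=\iint G\,d\sigma\,d\sigma'$.

On $Y$ put $\mu_i=p_i^*\mu$, $\Omega=\mu_1+\mu_2$ and $\nu=\mu_1\wedge\mu_2$. The form $\Omega$ is Kähler. The curvature of $\bar T$ is
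$$t=-i\sum_j\big(p_1^*\eta_j\wedge p_2^*\bar\eta_j+p_2^*\eta_j\wedge p_1^*\bar\eta_j\big).$$
Write $\sum\eta_j(z)\bar\eta_j(\zeta)=\mathcal K(z,\zeta)\,dz\,d\bar\zeta$ and
$$\beta(z,\zeta)=g\,\frac{|\mathcal K(z,\zeta)|^2}{\mathcal K(z,z)\mathcal K(\zeta,\zeta)} .$$
This is a smooth positive semidefinite kernel. Direct computation gives
$$0\le\beta\le g,\quad \int\beta(x,\cdot)\mu=1,\quad t\wedge\mu_i=0,\quad t^2=-2g\beta\nu,\quad \pm t\le g\Omega. \tag{5}$$
Off the diagonal, $G_{z\bar\zeta}=-\pi\mathcal K$.

Let $\phi_j$ be the nonconstant real orthonormal eigenfunctions, with $-dd^c\phi_j=\lambda_j\phi_j\mu$. Put $\beta_j=\int\beta\,(\phi_j\otimes\phi_j)\,\nu\ge0$. By [Z, Proposition 2.5.3],
$$\frac\varphi2=g\int G\beta\,\nu=g\sum_j\frac{\beta_j}{\lambda_j}=\sum_{j,l}G(i\eta_j\wedge\bar\eta_l,\ i\eta_l\wedge\bar\eta_j). \tag{6}$$

**Lemma 7.** We have $\sum\beta_j=g-1$ and $\varphi\ge(g-1)/2$.

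I recall a linear lower bound of this kind from recent work of Wilms, and claim no novelty for this lemma.

*Proof.* The kernel $\beta$ has trace $g$, and the constant function contributes $1$. Taking the trace after applying the Laplacian gives
$$\sum\lambda_j\beta_j=-\int_X (dd^c_x\beta)|_{y=x}=g\int_X dd^c\log\mathcal K(z,z)=4g(g-1).$$
Cauchy–Schwarz now gives $\sum\beta_j/\lambda_j\ge(g-1)/(4g)$. ∎

The next result is the archimedean substitute for (3).

**Proposition 8.** There are absolute constants $g_0$ and $C_1\ge1$ such that, for $g\ge g_0$,
$$\Theta:=\sum_{\lambda_j\le8g}\frac1{\lambda_j}\le C_1\frac{\varphi}{2g}.$$

*Proof.* We bound a regularised trace of $G$ from above and from below. The length of the thin part of $X$ enters the two bounds with coefficients $1/8$ and $1/4$, and this difference lets us eliminate it.

**Step 1: charts.** The collar lemma [B, Chapter 4] gives at most $3g-3$ disjoint annuli with essential cores, each with a conformal coordinate $s+i\theta\in(0,L)\times\mathbb R/2\pi\mathbb Z$. It also gives an absolute $r_0>0$ such that, about each point outside the sets $\{3\le s\le L-3\}$, the hyperbolic disc of radius $r_0$ is embedded and avoids the sets $\{4\le s\le L-4\}$.

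At each $x$ choose a chart onto $\{|z|<3\}$ centred at $x$. Use the flat coordinate if $3\le s(x)\le L-3$, and uniformise the hyperbolic disc otherwise. The mean value inequality gives
$$g\mu\le C\,dA\quad\text{on }|z|\le2. \tag{7}$$
Let $\sigma_x$ be the uniform probability measure on $|z|=1$, and put
$$M(x)=G(\sigma_x,\sigma_x)\ge0,\qquad \mathsf M=\int M\mu .$$

The function $h_x=\log^+(1/|z|)$, extended by zero, satisfies $dd^ch_x=\sigma_x-\delta_x$. Hence $\phi_j(x)=\sigma_x(\phi_j)+\lambda_j\int h_x\phi_j\mu$. By Bessel's inequality and (7),
$$\sum_{\lambda_j\le8g}\frac{\phi_j(x)^2}{\lambda_j}\le2M(x)+16g\int h_x^2\mu\le2M(x)+C .$$
Thus $\Theta\le2\mathsf M+C$. By Lemma 7, it suffices to prove $g\mathsf M\le C\varphi$.

Let $R$ be a large absolute constant, to be chosen at the end, and put $\varepsilon=R^{-1/2}$. Constants $C_R$ may depend on $R$, while constants $C$ do not. Call $x$ *deep* if it lies in a collar and $R^2\le s(x)\le L-R^2$. Let $I$ be the disjoint union of these intervals of $s$, and let $\ell$ be its total length. Put
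$$Z_x=\{|s-s(x)|\le R\}\ \text{ for deep }x,\qquad Z_x=\{|z|\le1\}\ \text{ otherwise}.$$
Let $dA_x$ be the area element at $x$ in the chart centred at $x$. By Gauss–Bonnet and the bound on the number of collars, the non-deep points have total $dA_x$-area at most $C_Rg$.

**Step 2: derivatives of $G$.** Let $u(y)$ be the derivative of $G(x,y)$ with respect to $x$ along a unit vector of a chart, where $|z(x)|\le1$. This function is harmonic away from $x$, and $\int u\mu=0$. Let $u^0$ be the corresponding derivative of $-\log|z(x)-z(y)|$.

Take a fixed cutoff $\chi$ supported in the chart and equal to $1$ on $|z|\le5/2$. The function $v=u-\chi u^0$ is smooth. Its Laplacian is bounded, has total mass zero, and is supported in $5/2\le|z|<3$. The Poincaré inequality on the disc gives $\mathcal D(v)\le C$.

Interior estimates now give $v=m+O(1)$ on $|z|\le2$, for some constant $m$. The maximum principle gives $u=m+O(1)$ elsewhere. Finally, $\int u\mu=0$ and (7) give $m=O(1)$. Thus
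$$|u-u^0|\le C\ \text{ on }|z|\le2,\qquad |u|\le C\ \text{ elsewhere}. \tag{8}$$
Integrating these bounds in both variables gives, for the flat distance on $Z_x$,
$$\Big|G(y,y')-M(x)-\log^+\frac1{\operatorname{dist}(y,y')}\Big|\le C_R\qquad(y,y'\in Z_x). \tag{9}$$

For deep $x$ we need more precision. Let $u_1,u_2$ be the derivatives with respect to $s(x),\theta(x)$. Let $u_1^0,u_2^0$ be those of $-\log|2\sinh((z(x)-z(y))/2)|$, where now $z=s+i\theta$. Put $r=s(y)-s(x)$. For $|r|\ge1$, the functions $u_1^0-\frac12\operatorname{sgn}r$ and $u_2^0$, and their gradients, are $O(e^{-|r|})$.

Repeat the preceding argument with a cutoff $\chi(r/R^2)$ that equals $1$ for $|r|\le R^2/2$ and is supported in $|r|<R^2$. The Laplacian of $v_j=u_j-\chi u_j^0$ is $O(R^{-4})$, so its $L^2$ norm is $O(R^{-3})$. The Poincaré constant of this cylinder is $O(R^2)$. Hence $\mathcal D(v_j)\le CR^{-2}$.

Cover $Z_x$ by $O(R)$ unit discs with bounded overlap. Interior estimates and Cauchy–Schwarz show that $v_j$ has oscillation $O(\varepsilon)$ on $Z_x$. With the maximum principle, we obtain constants $m_j(x)$ such that
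$$\begin{gathered}u_j=m_j(x)+u_j^0+O(\varepsilon)\quad\text{on }Z_x,\\ |u_1-m_1(x)|\le\tfrac12+C\varepsilon,\qquad |u_2-m_2(x)|\le C\varepsilon\quad\text{off }Z_x.\end{gathered} \tag{10}$$

**Step 3: the upper bound.** By (9), for a suitable $C_R$ the function
$$w_x=(M(x)-C_R-G(x,\cdot))_+$$
vanishes near $Z_x$. It satisfies $dd^cw_x\ge-\mu$, being the maximum of two functions with this property. If $u$ is real and harmonic away from $x$, and $|u-m|\le q$ off $Z_x$, then
$$2\int w_x\,du\wedge d^cu=-\int_{X\setminus Z_x}\big(q^2-(u-m)^2\big)\,dd^cw_x\le q^2. \tag{11}$$

Let $u_1,u_2$ be the two coordinate derivatives at $x$. The identity $G_{z\bar\zeta}=-\pi\mathcal K$ gives
$$g\beta\nu=4|\mathcal K|^2dA_xdA_y\le(|\nabla u_1|+|\nabla u_2|)^2\,\frac{dA_x}{2\pi}\frac{dA_y}{2\pi}.$$
Apply (11) and Minkowski's inequality. For deep $x$, (10) shows that the integral of $w_x\,g\beta\nu$ over $y$ is at most $(\frac18+C\varepsilon)\,dA_x/2\pi$. For other $x$, (8) bounds it by $C\,dA_x$.

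Integrating $M(x)-C_R\le G(x,y)+w_x(y)$ against $g\beta\nu$, and using (5) and (6), we get
$$g\mathsf M\le\frac\varphi2+\Big(\frac18+C\varepsilon\Big)\ell+C_Rg. \tag{12}$$

**Step 4: circle averages.** For $s\in I$, let $\gamma_s$ be the uniform probability measure on the corresponding circle. Put
$$U_s(y)=\frac{d}{ds}G(\gamma_s,y),\qquad m(s)=\gamma_s(m_1),\qquad q(s)^2=\int U_s^2\mu .$$
The circle average of $u_1^0$ is exactly $\frac12\operatorname{sgn}r$. So $U_s$ jumps by $1$ across the circle, and $U_s \bmod\mathbb Z$ is a smooth harmonic map $X\to\mathbb R/\mathbb Z$. Let $\vartheta_s$ be its differential.

By (10), the one-sided values of $U_s$ on the circle are $m(s)\pm\frac12+O(\varepsilon)$, and
$$|U_s-m(s)|\le\tfrac12+C\varepsilon\quad\text{everywhere}. \tag{13}$$
Since $\int U_s\mu=0$, we also have $|U_s|\le C$.

Let $\sigma$ be a complex measure of finite energy. Then $\sigma(U_s)$ is the derivative of the circle average of its potential, so
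$$\int_I|\sigma(U_s)|^2ds\le G(\sigma,\bar\sigma). \tag{14}$$
Take $\sigma=\sigma_y$. We have $\sigma_y(U_s)=U_s(y)$ outside a set of $s$ of length at most $2$. Integrating over $y$ gives
$$\int_Iq(s)^2ds\le\mathsf M+C. \tag{15}$$
Next let $Q_s$ be the Hermitian matrix $(i\int U_s\eta_j\wedge\bar\eta_l)_{j,l}$. By (6) and (14), its operator norm satisfies
$$\int_I\|Q_s\|^2ds\le\varphi/2. \tag{16}$$

We claim that
$$|m(s)|\le\|Q_s\|+C\varepsilon. \tag{17}$$

Suppose first that $\vartheta_s\ne0$. The probability measure $\pi_s$ proportional to $|\vartheta_s|^2dA$ equals $i\eta\wedge\bar\eta$ for a holomorphic form $\eta$ of norm one. Integrating the Laplacian of $e^{2\pi ijU_s}$, for each integer $j\neq0$, shows that $U_s\bmod\mathbb Z$ is uniformly distributed under $\pi_s$. By (13), $\pi_s(U_s)=m(s)+O(\varepsilon)$, which proves (17).

Suppose now that $\vartheta_s=0$. The circle then separates $X$ into two parts $X_\pm$ of positive genus, on which $U_s=m(s)\pm\frac12+O(\varepsilon)$. Choose a nonzero real harmonic form that is exact on $X_-$, and write it as $dh$ on the union of $X_-$ and the collar. Let $\mathcal H(s')$ be the integral of $|\nabla h|^2$ over the left side of the circle $s'$. The flux of $h$ through each circle is zero, so Wirtinger's inequality gives
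$$\mathcal H=\oint h\,\partial_sh\,d\theta\le\tfrac12\oint|\nabla h|^2d\theta=\tfrac12\mathcal H' .$$
Thus $\mathcal H(s)\le e^{-2}\mathcal H(s+1)$. The associated holomorphic form therefore has at least half its mass on $X_+$, so $Q_s$ has an eigenvalue at least $m(s)-C\varepsilon$. Symmetrically, it has one at most $m(s)+C\varepsilon$. This proves (17).

**Step 5: the lower bound.** Let $p(s)\,ds$ be the image on $I$ of $g\mu$, and put $e_s=\frac1{2\pi}\int|\vartheta_s|^2dA$. Stokes' theorem gives $2\pi e_s=|\oint *\vartheta_s|$, where the integral is over the circle $s$. Hence $\oint|\vartheta_s|^2d\theta\ge2\pi e_s^2$. If $e_s>0$, then $g\mu\ge\pi_s$ gives $p(s)\ge e_s$. This inequality is trivial if $e_s=0$.

The Lipschitz function $f=\operatorname{dist}(U_s,\mathbb Z)$ satisfies
$$\mathcal D(f)\le e_s,\qquad \gamma_s(f)\ge\tfrac12-|m(s)|-C\varepsilon,\qquad \mu(f)\le q(s).$$
Cauchy–Schwarz gives $(\gamma_s(f)-\mu(f))^2\le G(\gamma_s,\gamma_s)\mathcal D(f)$. Since $(\frac12-x)_+^2\ge\frac14-x$, it follows that
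$$p(s)\,G(\gamma_s,\gamma_s)\ge\tfrac14-|m(s)|-q(s)-C\varepsilon .$$
By (9), $M\ge G(\gamma_s,\gamma_s)-C_R$ on the circle $s$. Integrating, and using $M\geq0$ and (15)–(17), we get
$$g\mathsf M\ge\Big(\frac14-C\varepsilon\Big)\ell-\sqrt{\ell\varphi/2}-\sqrt{\ell(\mathsf M+C)}-C_Rg. \tag{18}$$

Now fix $R$ so large that the terms $C\varepsilon$ in (12) and (18) sum to at most $1/16$. Comparing the two inequalities, and using $g\le4\varphi$, gives $\ell\le C(\varphi+\mathsf M)$. Then (12) gives $g\mathsf M\le C\varphi+C\mathsf M$. For $g\ge2C$ we conclude that $g\mathsf M\le2C\varphi$. ∎

## 6. The gain at infinite places

For a smooth closed real $(1,1)$-form $\alpha$ on $Y$, write $\alpha_u=\alpha-dd^cu$ and
$$\mathcal E(\alpha,u)=-\int u\,(\alpha^2+\alpha\wedge\alpha_u+\alpha_u^2).$$
If $\alpha=c_1(\bar L)$, this equals $(\bar L-u)^3-\bar L^3$. In particular $\mathcal E(\alpha,u+v)=\mathcal E(\alpha,u)+\mathcal E(\alpha_u,v)$.

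We first show that a metric whose curvature has nonnegative trace can be made semipositive at no cost.

**Lemma 9.** Suppose the class of $\alpha$ is Kähler and $\alpha\wedge\Omega\ge0$. Then there is a continuous $v\ge0$ with $\alpha_v\ge0$ and $\mathcal E(\alpha,v)\ge0$.

*Proof.* Let $v_s$ be the least nonnegative function with $P_s=\alpha+s\Omega-dd^cv_s\ge0$. It is defined for $s>-s_0$, for some $s_0>0$. The standard theory of plurisubharmonic envelopes (Bedford–Taylor; see [BB]) shows that $v_s$ is continuous and that $v_sP_s^2=0$.

By its definition, $v_s$ is nonincreasing and convex in $s$, and it vanishes for large $s$. Hence, for a constant $C'$ depending on $\alpha$,
$$0\le v_s-v_{s+h}\le\min(v_s,C'h)\qquad(s,h\ge0).$$
Concavity of the Monge–Ampère energy gives, uniformly for bounded $s\geq0$ and small $h$,
$$\mathcal E(\alpha+(s+h)\Omega,v_{s+h})-\mathcal E(\alpha+(s+h)\Omega,v_s)\le3\int(v_s-v_{s+h})(P_s+h\Omega)^2=O(h^2).$$
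On the other hand,
$$\mathcal E(\alpha+(s+h)\Omega,v_s)-\mathcal E(\alpha+s\Omega,v_s)=-3h\int v_s\,\big(\alpha+(s+h)\Omega+P_s\big)\wedge\Omega\le0 .$$
So $s\mapsto\mathcal E(\alpha+s\Omega,v_s)$ is nonincreasing on $[0,\infty)$. It is zero for large $s$, so $v=v_0$ works. ∎

**Proposition 10.** There is an absolute $\gamma_\infty>0$ with the following property. If $g\ge g_0$ and $\alpha=c_1(\bar S)=a\mu_1+b\mu_2-t$, then there is a continuous $u$ with
$$\alpha_u\ge0,\qquad \int u\,\nu\ge0,\qquad \mathcal E(\alpha,u)\ge\gamma_\infty\varphi .$$

*Proof.* Integrals of functions on $Y$ are taken against $\nu$. Define the Laplacian and Dirichlet form by
$$(\square f)\nu=-dd^cf\wedge\Omega,\qquad \mathcal D_Y(f)=\int df\wedge d^cf\wedge\Omega.$$
Put $\psi=\varphi/(2g)$ and $\kappa=1/(16C_1^2+1)$.

**A test function.** Let $H=\sum_{\lambda_j\le8g}\lambda_j^{-1}\phi_j\otimes\phi_j$. By Lemma 7, the terms with $\lambda_j>8g$ contribute at most $(g-1)/(8g)\le\psi/2$ to the sum $\psi=\sum\beta_j/\lambda_j$. With Proposition 8, this gives
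$$\int H=0,\qquad \int H\beta\ge\frac\psi2,\qquad \|H\|_2\le C_1\psi,\qquad \mathcal D_Y(H)\le2C_1\psi .$$
Put $r=2C_1^2\psi$ and $H'=(H+r)_+$. Since $(x+r)_+\le x+r+x^2/(4r)$, we have $\int H'\le r+\psi/8$. Also $\int H'\beta\ge r+\psi/2$. Therefore
$$\int H'(\beta-1-\kappa)\ge\frac\psi4,\qquad \mathcal D_Y(H')\le2C_1\psi. \tag{19}$$

**An obstacle problem.** Let $F$ maximise
$$2\int F(\beta-1-\kappa)-\mathcal D_Y(F)$$
among nonnegative functions in $W^{1,2}(Y)$. A maximiser exists because $\int(\beta-1-\kappa)<0$. By standard regularity for the obstacle problem [KS, Chapter IV], $F\in W^{2,p}$ for all $p<\infty$, and
$$\square F=(\beta-1-\kappa)\,\mathbf 1_{\{F>0\}}\quad\text{almost everywhere}. \tag{20}$$

Multiplying (20) by $F$ shows that the maximum equals $\mathcal D_Y(F)$. Testing with multiples of $H'$ and using (19) gives $\mathcal D_Y(F)\ge\psi/(32C_1)$. Consequently
$$J:=\int F(\beta-1)=\mathcal D_Y(F)+\kappa\int F\ \ge\ \frac{\psi}{32C_1}. \tag{21}$$

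**The energy gain.** Put $f=F-\int F$. Then
$$\mathcal E(\alpha,\kappa f)=-3\kappa\int f\alpha^2-3\kappa^2\int df\wedge d^cf\wedge\alpha-\kappa^3\int F\,(dd^cF)^2 .$$
By (5), $\alpha^2=(2ab-2g\beta)\nu$, so the first term equals $6\kappa gJ$. Since $\alpha\le2g\Omega$, the second term is at least $-6\kappa^2gJ$.

For the third term, apply the inequality $4xy\le(x+y)^2$ to the eigenvalues of $dd^cF$. With (5) and (20), this gives
$$(dd^cF)^2\le\tfrac12(\square F)^2\nu\le\tfrac12(g\beta+4)\nu .$$
Since $F\ge0$, and $\int F\le J/\kappa$ by (21),
$$\int F(dd^cF)^2\le\tfrac12\Big(gJ+(g+4)\int F\Big)\le\frac{2gJ}\kappa .$$
Altogether,
$$\mathcal E(\alpha,\kappa f)\ge(6\kappa-8\kappa^2)\,gJ\ge\frac{5\kappa\varphi}{64C_1}.$$

**Semipositivity.** Replace $f$ by $f'=e^{-h\square}f$ with $h>0$ small. This function is smooth and has mean zero, and $\square f'\ge-2$ by (20). As $h\to0$ it converges to $f$ uniformly and in $W^{2,2}$. So we may assume $\mathcal E(\alpha,\kappa f')\ge\kappa\varphi/(16C_1)$. Moreover,
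$$\alpha_{\kappa f'}\wedge\Omega=(a+b+\kappa\square f')\,\nu\ge0 .$$
Apply Lemma 9 to $\alpha_{\kappa f'}$ to obtain $v\geq0$. Then $u=\kappa f'+v$ has the required properties, with $\gamma_\infty=\kappa/(16C_1)$. ∎

## 7. The height inequalities

**Proof of Theorem 4.** Put $\gamma=\min(1/30,\gamma_\infty)$ over number fields, and $\gamma=1/30$ over function fields. Let $\bar L=\bar S-\sum_vu_v$, where the $u_v$ are given by Propositions 6 and 10. Almost all of them vanish. The bundle $\bar L$ satisfies the hypotheses of Proposition 5. Hence
$$\bar S^3+\gamma\varphi\le\bar L^3\le3(S^2)(\bar L\bar\xi_1\bar\xi_2)\le3(S^2)(\bar S\bar\xi_1\bar\xi_2).$$
By (F1),
$$\begin{gathered}\bar S^3=3(A+B)(AB-A-B-n)\frac{\bar\omega^2}{n^2}-\bar\omega^2+\varphi,\\ S^2=2(AB-A-B)-n,\qquad \bar S\bar\xi_1\bar\xi_2=(A+B-1)\frac{\bar\omega^2}{n^2}\le(A+B)\frac{\bar\omega^2}{n^2}.\end{gathered}$$
Substituting, we obtain
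$$(1+\gamma)\varphi\le\bar\omega^2+3(A+B)(AB-A-B)\frac{\bar\omega^2}{n^2}.$$
Since $\bar\omega^2\geq0$, the theorem follows. ∎

**Proof of Theorem 1.** Nefness gives $A,B\geq1$ and $AB\ge g$. So $(\star)$ implies $2\sqrt g\le A+B<cg$. Choose $c\le\gamma/6$ small enough that this forces $g\ge g_0$. Since $2g-2\ge g$, Theorem 4 gives
$$(1+\gamma/2)\,\bar\omega^2\ge(1+\gamma)\,\varphi.$$
By (1),
$$\langle\Delta_\xi,\Delta_\xi\rangle\ge\bar\omega^2-\varphi\ge\frac{\gamma}{2(1+\gamma)}\bar\omega^2\ge c\,\bar\omega^2 .$$

Over a number field, Lemma 7 gives $\bar\omega^2\ge\varphi\ge(g-1)[k:\mathbb Q]/2$. Over a function field, $\bar\omega^2\ge\varphi>0$ if there is a place of bad reduction. If there is none and $X$ is not isotrivial, then $\bar\omega^2>0$ by the Arakelov–Szpiro theorem [Z, Corollary 1.3.4]. ∎

## 8. Curves satisfying $(\star)$

We now work over an algebraically closed field. For an irreducible curve $C\subset Y$ other than a fibre, put $d_i=C\cdot F_i$ and $q=2d_1d_2-C^2$. The Hodge index theorem gives $(T\cdot C)^2\le2gq$.

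In characteristic zero, adjunction and the Hurwitz formula for $p_1|_C$ give $C^2\ge-(2g-2)d_2$. Therefore
$$q\le2d_1d_2+2gd_2,\qquad T\cdot C\le2\sqrt{gd_1d_2}+2g\sqrt{d_2}. \tag{22}$$

**Lemma 11.** In characteristic zero, suppose that $\rho g(F_1+F_2)-T$ is nef, where $0<\rho\le1/4$. Then $AF_1+BF_2-\Delta$ is nef for some $A,B$ with $AB(A+B)\le288\sqrt\rho\,g^2$.

*Proof.* Nefness implies $\rho^2g\ge1$, so $\rho\ge1/g$. Put $a=1/(2\sqrt\rho)$ and $b=6g\sqrt\rho$. We show that $T\cdot C\le ad_1+bd_2$ for every irreducible $C$. This is clear for fibres.

If $d_2\ge1/(4\rho)$, then (22) gives
$$T\cdot C\le(ad_1+2g\sqrt\rho\,d_2)+4g\sqrt\rho\,d_2=ad_1+bd_2 .$$

Suppose that $d_2<1/(4\rho)$. The correspondence $C'=C^t\circ C-d_1\Delta$ is effective, and both its degrees equal $d_1(d_2-1)$. Since $\Delta\cdot(C^t\circ C)=C^2$, we have $T\cdot C'=2gd_1-q$. Nefness gives $2gd_1-q\le2\rho gd_1d_2$. With (22), this yields
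$$d_1(1-\rho d_2-d_2/g)\le d_2,$$
so $d_1\le2d_2$. Thus $T\cdot C\le\rho g(d_1+d_2)\le3\rho gd_2\le bd_2$.

Take $A=a+1\le2a$ and $B=b+1\le2b$. Since $ab=3g$ and $a\le b$, the stated bound follows. ∎

We also use the following observation, valid in any characteristic. If $X$ maps birationally onto a curve of degree $d$ in projective space, then
$$d(F_1+F_2)-\Delta\ \text{ is nef}. \tag{23}$$
Indeed, the minors $x_iy_j-x_jy_i$ give sections of this class with only finitely many common zeros.

**Proof of Theorem 2.**

(a) After increasing $A$ and $B$ slightly, "nef" in $(\star)$ may be replaced by "ample". This is an open condition in families. By (23), any curve of large genus that is birational to a plane curve of degree $O(\sqrt g)$ satisfies $(\star)$. This includes smooth plane curves.

It remains to construct such a curve in every large genus and every characteristic. Take $d$ minimal with $\binom{d-1}2\ge g$. By Gauss's theorem on sums of three triangular numbers,
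$$\binom{d-1}2-g=\sum_{i=1}^3\binom{m_i}2,\qquad 1\le m_i\le\sqrt{2d}+1 .$$
On the toric surface obtained by blowing up three noncollinear points of $\mathbb P^2$, the class $dH-\sum m_iE_i$ is very ample for large $d$. By Bertini's theorem it contains a smooth connected curve, and this curve has genus $g$. Density follows from the irreducibility of $\mathcal M_g$.

(b) Put $\rho=4/\sqrt N$, with $N$ so large that $288\sqrt\rho<c$. If $g\le N$, a fibre is a curve of the stated kind. So assume $g>N$, and suppose that $(\star)$ fails.

By Lemma 11, some irreducible $C$ has $T\cdot C>\rho gd$, where $d=d_1+d_2$. By (22),
$$\rho gd<d\sqrt g+2g\sqrt d\le\tfrac12\rho gd+2g\sqrt d .$$
Hence $d<16/\rho^2=N$. Also $C\cdot\Delta>\rho g\ge g/N$.

(c) A complete intersection of multidegree $(e_i)$ and degree $d$ has $2g-2=d\,(\sum(e_i-1)-2)$. Only finitely many multidegrees with all $e_i\ge2$ have a given value of $\sum(e_i-1)$. So $d/g\to0$ as $g\to\infty$, and (23) and Lemma 11 apply.

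Finally, suppose that $\operatorname{End}(\operatorname{Jac}X)=\mathbb Z$ and that the gonality exceeds $N^2$. Then $g>N^2$. If $(\star)$ fails, take $C$ as in (b). It acts on the Jacobian as an integer $-m$, so
$$C\cdot\Delta=d_1+d_2+2gm,\qquad q=2gm^2.$$
The conditions in (b), together with (22), give $1\le m\le N$. The effective divisors $C(x)+mx$ are linearly equivalent, vary with $x$, and have degree at most $2N$. This contradicts the hypothesis on the gonality. ∎

**Proof of Corollary 3.** Suppose that $\Delta_\xi=0$ for a complex curve satisfying $(\star)$. Spread out the curve and the rational equivalence over a variety over $\overline{\mathbb Q}$. After shrinking the base, both $(\star)$ and the rational equivalence hold in every closed fibre. Such a fibre is a curve over a number field with height zero, contradicting Theorem 1.

By [Z, Theorem 1.5.5], the Ceresa cycle vanishes in the rational Chow group if and only if $\Delta_\xi$ does. The last assertion now follows from Theorem 2(a). ∎
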